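\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cZ{\mathcal Z}
\def\eps{\varepsilon}
\renewcommand{\d}{\delta}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}
\title{Gumbel limit laws for the inner and outer radius\\ of planar internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider internal diffusion limited aggregation on $\Z^2$, whose cluster with $\pi r^2$ particles is known to lie within $O(\log r)$ of the disc of radius $r$. We prove that its largest deviations from the disc have limit laws. More precisely, the outer and the inner error, centred by $\pi^{-1/2}(\log r-\frac34\log\log r)$, each converge in distribution to a randomly shifted Gumbel variable. The proof splits the displacement of the front over dyadic scales, and shows that the lateness of a site equals a log-correlated Gaussian field plus a tight and essentially local correction.
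\end{abstract}

\section{Introduction}
We study the boundary of the internal diffusion limited aggregation (internal DLA) cluster in the plane. The model, introduced in \cite{MD,DF}, is defined as follows. Set $A_0=\emptyset$. Given $A_{n-1}$, the $n$th particle performs a simple random walk on $\Z^2$ from the origin and settles at the first site it visits outside $A_{n-1}$. Adding this site to $A_{n-1}$ gives $A_n$. Write
\[
r(n)=\sqrt{n/\pi},\qquad \mathcal E^+_n=\max_{z\in A_n}|z|-r(n),\qquad \mathcal E^-_n=r(n)-\min_{z\notin A_n}|z| .
\]
We call $\mathcal E_n^+$ and $\mathcal E_n^-$ the \textbf{outer} and \textbf{inner error}.

Lawler, Bramson and Griffeath \cite{LBG} proved that both errors are $o(r)$, and Lawler \cite{Law} improved this to $r^{1/3+o(1)}$. The bound $O(\log r)$ is due to Jerison, Levine and Sheffield \cite{JLS1} and to Asselah and Gaudilli\`ere \cite{AG1,AG2}. In the other direction, the larger error exceeds $c\sqrt{\log r\log\log r}$ infinitely often \cite{AG3}. The true size of the errors is asked for in \cite[Section 3]{JLS1}. It is conjectured to be logarithmic in \cite{AG3}, in agreement with the simulations of \cite{MD,FL}. Here we determine the errors up to convergence in distribution.

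\subsection{Main results}
We start from a single site $z$. Let $\tau_z=\min\{n:z\in A_n\}$, and let $L(z)=r(\tau_z)-|z|$ be the \emph{lateness} of $z$.

\begin{theorem}\label{T:site}
Internal DLA can be coupled with a centred Gaussian field $(G_z)_{z\in\Z^2\setminus\{0\}}$, satisfying
\[
\cov(G_z,G_{z'})=\frac1{2\pi}\log\frac{|z|}{1+|z-z'|}+O(1)\qquad\text{when }\big||z|-|z'|\big|\le1,
\]
in such a way that for all $z\ne0$ and $t,p>0$
\[
\P\big(|L(z)+G_z|>t\big)\le C\exp(-ct^{13/12})+C_p|z|^{-p}.
\]
\end{theorem}

Our main result concerns the extreme sites.

\begin{theorem}\label{T:main}
There are random variables $\cZ^+,\cZ^-$ with values in $(0,\infty)$ such that, for either sign and all $x\in\mathbb R$,
\[
\lim_{n\to\infty}\P\Big(\mathcal E_n^\pm\le\frac1{\sqrt\pi}\Big(\log r(n)-\frac34\log\log r(n)\Big)+x\Big)=\E\exp\big(-\cZ^\pm e^{-2\sqrt\pi\,x}\big).
\]
\end{theorem}

\subsection{Consequences and conjectures}
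By Theorem \ref{T:site}, $L(z)/\sqrt{\log|z|}$ converges in law as $|z|\to\infty$ to a centred Gaussian of variance $1/(2\pi)$. Gaussian limits were known for macroscopic averages of the fluctuations: see \cite{JLS2}, and \cite{BSY} for recent work on cylinders. By Theorem \ref{T:main}, the thinnest centred annulus containing the boundary of $A_n$ has width $\frac2{\sqrt\pi}(\log r-\frac34\log\log r)$ up to a tight error. The conjecture of \cite{AG3} follows as well.

We do not identify $\cZ^\pm$. We conjecture that each is the integral of a deterministic function of the direction against the critical multiplicative chaos of the limiting field on the circle. We expect this function to be non-constant, so that the limit laws remember the lattice.

\subsection{Sketch of proof and heuristics}
Our decomposition over scales resembles an idea of Berestycki and Silvestri \cite{BS}. To locate the front of a constrained Hastings--Levitov cluster, they group particles by their dyadic distance from the front, and observe that all scales push it equally. They control each scale by a martingale inequality, and iterate along a geometric sequence of sizes.

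In internal DLA the same happens for the variance of the push. When the cluster reaches $z$, about $2d^2$ random walk steps have been taken from a site $y$ at depth $d$. Each moves the front at $z$ by a centred amount of order $|y-z|^{-2}$. The sites at distance about $2^j$ from $z$ therefore contribute a variance of order
\[
2^{2j}\times2^{2j}\times2^{-4j}=1,
\]
the factors being the number of sites, the number of steps per site and the squared push. The exact value is $(\log2)/(2\pi)$, and the sum over $j$ gives $G_z$. We make this rigorous by repeatedly halving the width of a strip which contains the front near $z$. Each scale is controlled conditionally on all the randomness further away. This keeps the estimates valid at the exceptional sites where $G_z$ is extreme.

The correction $L(z)+G_z$ is of order one, so it affects the limit law. We show that it is almost a local function of the randomness, by running two clusters with different sources on the same steps. We then compare the corrected field with a branching random walk carrying independent marks.

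Several tools are borrowed. Stacks of instructions and the comparison with a deterministic odometer appear in \cite{DF,LP,FL}. Testing the cluster against Green functions and Poisson kernels, and excluding thin tentacles, are ideas from \cite{LBG,JLS1,AG2}. The decomposition into coarse, branching and local fields follows \cite{BDZ,DRZ}, and the use of sums over pairs follows \cite{DZ}.

\section{Proof of Theorem \ref{T:site}}
We identify $\mathbb R^2$ with $\mathbb C$, and write $B(x,s)=\{y\in\Z^2:|y-x|\le s\}$. Constants $c,C$ may change from line to line, and $O(R^{-\infty})$ means $O(R^{-p})$ for every $p$. From the literature on internal DLA we only need the following consequence of \cite[Theorem 1]{JLS1}: with $r=r(n)$,
\begin{equation}\label{JLS}
\P\big(B(0,r-\log^2r)\subset A_n\subset B(0,r+\log^2r)\big)=1-O(r^{-\infty}).
\end{equation}

\subsection{The Gaussian field}
Attach to the sites i.i.d.\ data $\omega_y=((\xi_{y,k})_{k\ge1},\beta_y)$. The \emph{instructions} $\xi_{y,k}$ are independent uniform unit lattice vectors, and $\beta_y$ is a planar Brownian motion with covariance $\frac t2I$. Applying the Koml\'os--Major--Tusn\'ady coupling \cite{KMT} in the two diagonal directions, we arrange that
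\begin{equation}\label{KMT}
\P\big(|\xi_{y,1}+\dots+\xi_{y,k}-\beta_y(k)|>C\log k+t\big)\le Ce^{-ct}\qquad(k\ge1,\ t\ge0).
\end{equation}
We build the cluster by letting the $k$th step taken from $y$, by whichever particle, be $\xi_{y,k}$. Let $u_n(y)$ count the steps taken from $y$ by the first $n$ particles. Note that $u_n=0$ outside $A_n$.

For $f:\Z^2\to\mathbb R$ let $\bar f(y)$ be the average of $f$ over the neighbours of $y$. Set $\Delta f=\bar f-f$, $\partial_ef(y)=f(y+e)-\bar f(y)$ and $|\partial f|=\max_e|\partial_ef|$. For $w:\Z^2\to\Z_{\ge0}$ put
\[
\cN^\Lambda(w,f)=\sum_{y\in\Lambda}\sum_{k\le w(y)}\partial_{\xi_{y,k}}f(y),
\]
and omit $\Lambda$ when it is $\Z^2$. Summing the increments of $f$ along all trajectories gives
\begin{equation}\label{balance}
\sum_{y\in A_n}f(y)-nf(0)=\sum_yu_n(y)\Delta f(y)+\cN(u_n,f).
\end{equation}

The potential kernel $a$ satisfies $\Delta a=1_{\{0\}}$ and, by \cite{FU},
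\begin{equation}\label{kernel}
a(y)=\tfrac2\pi\log|y|+a_0+a_1(y)+O(|y|^{-4}),
\end{equation}
with $a_0$ constant and $a_1$ smooth and homogeneous of degree $-2$. For large $\rho$ define
\[
W_\rho(y)=\big(|y|^2-\rho^2+2\rho^2\log\rho+\pi\rho^2(a_0-a(y))\big)1_{\{|y|<\rho\}},\qquad\mu_\rho=\Delta W_\rho+\pi\rho^21_{\{0\}}.
\]
Then $\mu_\rho$ is uniformly bounded, equals $1$ for $|y|<\rho-1$ and vanishes for $|y|\ge\rho+1$. By summation by parts,
\begin{equation}\label{balance2}
\sum_y\mu_\rho(y)f(y)-\pi\rho^2f(0)=\sum_yW_\rho(y)\Delta f(y).
\end{equation}
Let $V(t)=(t^2-1-2\log t)1_{\{t<1\}}$. Set $v_\rho(y)=\rho^2V(|y|/\rho)$ if $|y|\ge\rho/4$, and $v_\rho(y)=W_\rho(y)$ otherwise. Then $|v_\rho-W_\rho|\le C$ and, with $d_\rho(y)=(\rho-|y|)_+$,
\begin{equation}\label{v}
2d_\rho^2\le v_\rho\le2d_\rho^2+\frac{Cd_\rho^3}\rho\ \text{ if }|y|\ge\frac\rho4,\qquad
0\le v_\rho\le C\rho^2\log\frac\rho{1+|y|}\ \text{ otherwise}.
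\end{equation}
Finally let $P_z(y)=(|z|^2-|y|^2)/(2\pi|z||z-y|^2)$. Its gradient is the complex conjugate of $z/(\pi|z|(z-y)^2)$. For sites $z$ outside a large fixed disc we define
\[
G_z^\Lambda=\sum_{y\in\Lambda\setminus\{z\}}\beta_y\big(v_{|z|}(y)\big)\cdot\nabla P_z(y),\qquad G_z=G_z^{\Z^2},
\]
and inside that disc we set $G_z=0$. Write $\cC_K(R)=\{z\in\Z^2:||z|-R|\le K\}$.

\begin{lemma}\label{L:cov}
Fix $K\ge1$, on which constants may depend. Let $z,z'\in\cC_K(R)$ and $2K\le D\le R/2$, and write $G^D=G^{B(0,R-D)}$.
\begin{itemize}
\item[(a)] We have $2\pi\cov(G_z,G_{z'})=\log\frac R{1+|z-z'|}+O(1)$ and $2\pi\cov(G^D_z,G^D_{z'})=\log\frac R{D+|z-z'|}+O(1)$.
\item[(b)] There is an absolute constant $c_0$ such that, for fixed $D$, $|z-z'|\le D/4$ and $R\to\infty$,
\[
2\pi\cov(G^D_z,G^D_{z'})=\log(R/D)+c_0+O\big(D^{-1}+|z-z'|^2D^{-2}\big)+o(1).
\]
\item[(c)] For fixed $D$ and $\eps>0$, both expressions in (a) equal $\kappa(z/|z|,z'/|z'|)+o(1)$, uniformly in $|z-z'|\ge\eps R$. Here $\kappa$ is a fixed function, continuous off the diagonal.
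\end{itemize}
\end{lemma}
\begin{proof}
The covariances are sums over $y$ of $\frac12\min(v_{|z|},v_{|z'|})\nabla P_z\cdot\nabla P_{z'}$. Let $s$ be the relevant denominator in (a). By \eqref{v}, the sites $|y|<R/2$ contribute $O(1)$. Elsewhere the summand is $O(|y-z|^{-1}|y-z'|^{-1})$, so the sites $|y-z|\le2s$ contribute $O(1)$ too. (For $G^D$, both distances are at least $D/2$.) On the remaining sites the summand is
\[
\frac{d_{|z|}(y)^2}{\pi^2|y-z|^4}+O\Big(\frac s{|y-z|^3}+\frac1{R|y-z|^2}\Big),
\]
and those with $|y|>R-D$, which are absent for $G^D$, would contribute $O(1)$. Polar coordinates around $z$ now give (a).

In (b) with $z=z'$, replacing the sum by an integral costs $O(1/D)+o(1)$. Integrating over the angle leaves
\[
2\int_0^{(R-D)/|z|}V(t)\frac{t(1+t^2)}{(1-t^2)^3}\,dt=\log(R/D)+c_0+O(1/D)+o(1).
\]
Comparing the two sums term by term gives $\E(G_z^D-G_{z'}^D)^2=O(D^{-1}+|z-z'|^2D^{-2})$, and (b) follows. In (c), scaling by $R$ gives a Riemann sum whose integrand is bounded, apart from a logarithmic singularity at $0$.
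\end{proof}

Call an event \emph{$(s,p)$-rare at $z$} if its conditional probability given $(\omega_y:|y-z|>s)$ is almost surely at most $p$. The next two lemmas produce such events.

\begin{lemma}\label{L:noise}
Fix a finite set $\Lambda$, a function $f$, and functions $w:\Lambda\to\Z_{\ge0}$ and $b:\Lambda\to[1,\infty)$. Given the data outside $\Lambda$, the following holds with probability at least $1-4e^{-t^2}$: for all $n$ such that $|u_n-w|\le b$ on $\Lambda$,
\[
|\cN^\Lambda(u_n,f)-\cN^\Lambda(w,f)|\le Ct\Big(\sum_\Lambda b\,|\partial f|^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Consider the instructions $(y,k)$ with $y\in\Lambda$ and $|k-w(y)|\le b(y)$. Let $M$ be the running sum of $\partial_{\xi_{y,k}}f(y)$ over those which have been used, and $M'$ the sum over all of them. At the times $n$ in question, the difference to be bounded is $M-M'$. Each instruction is used at most once, and the pair $(y,k)$ is known before it is read. Hence $\exp(\theta M-\frac{\theta^2}2\sum_{\rm used}|\partial f|^2)$ is a supermartingale, and the sum in the exponent never exceeds $3\sum_\Lambda b|\partial f|^2$. The maximal inequality bounds $M$, and Hoeffding's inequality bounds $M'$.
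\end{proof}

\begin{lemma}\label{L:cross}
A simple random walk travels a distance $h$ before leaving a given finite set $S$ with probability at most $C\exp(-ch/\sqrt{|S|})$.
\end{lemma}
\begin{proof}
The $k$-step transition probabilities are $O(1/k)$, so from any point the walk leaves $S$ within $C|S|$ steps with probability at least $1/2$. For any $t$, the probability in question is thus at most $Ce^{-ct/|S|}+Ce^{-ch^2/t}$. Take $t=h\sqrt{|S|}$.
\end{proof}

\subsection{The push of one scale}
Fix a site $z$ with $R=|z|$ large. We only consider $n$ in the window $|r(n)-R|\le R^{1/20}$. A \emph{scale} is a power of two $\d\in[\d_0,R^{2/3}]$, where $\d_0$ is a large fixed power of two. Set
\[
\eta=\d^{4/5},\qquad\Lambda_\d=B(z,16\d^4)\cap B(0,2R).
\]
Say that $n$ is \emph{$\d$-regular} if $|u_n-v_R|\le\d(\d+d_R)\log^2\d$ on $\Lambda_\d$. In that case $\sum_{\Lambda_\d}u_n\le\d^{20}$.

A pair $(x,\bar\rho)$ is \emph{$\d$-admissible} if
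\[
x\in B(z,3\d^4),\qquad\bar\rho\in R+\Z,\qquad|\bar\rho-R|\le4\d,\qquad R/2\le|x|\le\bar\rho-\eta.
\]
Let $x^*=\bar\rho^2x/|x|^2$ and $\ell=|x^*-x|$. Then $\ell\asymp\bar\rho-|x|$ and $|x^*-z|\le13\d^4$. Lattice functions, including $a(y-\cdot)$, are evaluated at $x^*$ by bilinear interpolation. To the pair we associate the test function
\[
f(y)=\frac1{2\ell}\Big(a(y-x^*)-a(y-x)-\frac2\pi\log\frac{\bar\rho}{|x|}\Big).
\]
Let $\cF_\d$ be the set of these $O(\d^9)$ functions. By \eqref{kernel}, at distance more than $3$ from $x$ and $x^*$ the function $2\ell f$ differs by $O(|y-x|^{-2}+|y-x^*|^{-2})$ from the Green function
\begin{equation}\label{green}
g(y)=\frac2\pi\log\frac{|x||y-x^*|}{\bar\rho|y-x|}=\frac1\pi\log\Big(1+\frac{(\bar\rho^2-|x|^2)(\bar\rho^2-|y|^2)}{\bar\rho^2|y-x|^2}\Big).
\end{equation}
The increments of the difference are $O(|y-x|^{-3}+|y-x^*|^{-3})$. Since $\nabla g/(2\ell)$ is the conjugate of $x/(\pi|x|(y-x)(y-x^*))$, we obtain
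\begin{align}
|\partial f|(y)&\le C(1+|y-x|)^{-1}(1+|y-x^*|)^{-1}&&\text{for all }y,\label{F1}\\
|\partial_ef(y)-e\cdot\nabla P_z(y)|&\le C\d^4|y-z|^{-3}&&\text{for }y\in B(0,2R)\setminus\Lambda_\d.\label{F2}
\end{align}
The scale $\d$ is \emph{good} if the following hold for all $\d$-regular $n$.
\begin{itemize}
\item[(G1)] $|G_z^{\Lambda_\d}|\le\eta$, and $|\cN^{\Lambda_\d}(u_n,f)|\le\eta$ for all $f\in\cF_\d$.
\item[(G2)] With $\Lambda=\Lambda_\d\setminus\Lambda_{\d/2}$, we have $|\cN^\Lambda(u_n,f)-G^\Lambda_z|\le\eta\d'/\d$ for all scales $\d'<\d$ and $f\in\cF_{\d'}$.
\item[(G3)] If $x\in A_n\cap B(z,\d^4)$ and $||x|-R|\le R/2$, then $|A_n\cap B(x,\d/4)|>\d^{11/6}$.
\end{itemize}

\begin{lemma}\label{L:good}
The event that $\d$ is not good is $(16\d^4,C\exp(-c\d^{13/12}))$-rare at $z$.
\end{lemma}
\begin{proof}
Condition on the data outside $\Lambda_\d$ and put $w=\lfloor v_R\rfloor$. By a union bound it suffices to treat one $f$, or one $x$.

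In (G1), $\var G_z^{\Lambda_\d}\le C\log^2\d$. Moreover $\d+d_R(y)\le C(\d/\eta)\max(|y-x|,|y-x^*|)$. So \eqref{v} and \eqref{F1} give
\[
\sum_{\Lambda_\d}\big(w+\d(\d+d_R)\log^2\d\big)|\partial f|^2\le C(\d/\eta)^2\log^3\d.
\]
By Lemma \ref{L:noise}, and Hoeffding's inequality for $\cN^{\Lambda_\d}(w,f)$, the failure probability is at most $C\exp(-c\d^{6/5}/\log^3\d)$.

In (G2) there are $O(\d^8)$ sites, all at distance of order $\d^4$ from $z$. We make three replacements. First, replace $u_n$ by $w$: the sum in Lemma \ref{L:noise} is $O(\d^{-3}\log^2\d)$. Second, replace $\partial_ef$ by $e\cdot\nabla P_z$. By \eqref{F2}, the error is a sum of independent centred terms whose squared bounds add up to $O((\d'/\d)^8\log\d)$. Third, replace $\sum_{k\le w(y)}\xi_{y,k}$ by $\beta_y(v_R(y))$. By \eqref{KMT}, the error is a sum of $O(\d^8)$ independent centred terms of subexponential norm $O(\d^{-8}\log\d)$. By Lemma \ref{L:noise} and the inequalities of Hoeffding and Bernstein, each error exceeds $\eta\d'/(3\d)$ with probability at most $C\exp(-c\eta^2/\log\d)$.

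In (G3), let $Q=B(x,\d/4)$. Call an entrance of a particle into $Q$ a trial if at most $\d^{11/6}$ sites of $Q$ are occupied at that moment. The trial succeeds if the particle travels a distance $\d/10$ within those sites. By Lemma \ref{L:cross}, this has probability at most $Ce^{-c\d^{1/12}}$ given the past. If (G3) fails at $x$, then by connectedness at least $\d/8$ particles have settled in $B(x,\d/8)$. So at least $\d/8$ of the first $\d^{20}$ trials succeed, which has probability at most $(C\d^{20}e^{-c\d^{1/12}})^{\d/8}$.
\end{proof}

Let $\d(z)$ be the smallest scale such that all larger scales are good. Let $\Omega_z$ be the event that $|G_z|\le R^{1/100}$, that $\d(z)\le R^{1/100}$, and that for all $n$ in the window
\begin{equation}\label{apriori}
B(0,R-\sqrt R)\subset A_n\subset B(0,R+\sqrt R),\qquad\max_y|u_n(y)-v_R(y)|\le R^{9/8}.
\end{equation}

\begin{lemma}\label{L:apriori}
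We have $\P(\Omega_z)=1-O(R^{-\infty})$.
\end{lemma}
\begin{proof}
By \eqref{JLS} and Lemmas \ref{L:cov} and \ref{L:good}, only the last bound needs proof. The number of visits of a walk to a site before it leaves $B(0,2R)$ is dominated by a geometric variable of mean $O(\log R)$. We may thus assume that $u_n\le R^2\log^4R$. By \eqref{balance} and \eqref{balance2}, for $|x|\le2R$,
\[
u_n(x)-W_{r(n)}(x)=\sum_y(1_{A_n}-\mu_{r(n)})(y)\,a(y-x)-\cN(u_n,a(\cdot-x)).
\]
With probability $1-O(R^{-\infty})$ both terms are $O(R\log^4R)$, by \eqref{JLS} and by Lemma \ref{L:noise} with $w=0$ and $t=\log R$. Finally $|W_{r(n)}-v_R|\le CR^{21/20}\log R$.
\end{proof}

\subsection{Halving the width of the front}
Put $\d_y=\max(\d,|y-z|^{1/4})$. Say that $(n,\rho)$ is \emph{$\d$-flat} if, for all sites $y$,
\[
|u_n(y)-v_\rho(y)|\le\d_y(\d_y+d_\rho(y)),\qquad\text{and}\qquad1_{A_n}(y)=1_{\{|y|<\rho\}}\ \text{ if }\ \big||y|-\rho\big|\ge\d_y.
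\]

\begin{prop}[Local shape]\label{P:flat}
Assume that $\Omega_z$ holds. Let $\d_*$ be a scale with $\d(z)\le\d_*\le R^{1/100}$, and let $\rho\in R+\Z$ satisfy $|\rho-R|\le2\d_*$. If $|r(n)+G_z-\rho|\le1$, then $(n,\rho)$ is $\d_*$-flat.
\end{prop}
\begin{proof}
Flatness at the largest scale follows from \eqref{apriori}. Suppose that $(n,\rho)$ is $\d$-flat, with $\d\ge\d_*$. We draw two consequences.

First, $|v_\rho-v_R|\le C\d(\d+d_R)\log(2+d_R)$, so $n$ is $\d'$-regular for all scales $\d'\ge\d$. Summing (G2) over the scales larger than $\d'$ gives
\begin{equation}\label{far}
\big|\cN(u_n,f)-G_z-\cN^{\Lambda_{\d'}}(u_n,f)+G_z^{\Lambda_{\d'}}\big|\le C\d(\d')^{-1/5}\qquad(f\in\cF_\d,\ \d'\ge\d).
\end{equation}

Second, let $(x,\bar\rho)$ be $\d$-admissible with $\bar\rho\ge\rho$. Subtracting \eqref{balance2} from \eqref{balance} yields
\begin{equation}\label{identity}
u_n(x)-v_\rho(x)=u_n(x^*)+2\ell\big(r(n)-\rho+\cN(u_n,f)\big)-{\sum_y}'(1_{A_n}-\mu_\rho)(y)g(y)+\mathrm{Err},
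\end{equation}
where $\sum'$ omits the sites within distance $3$ of $x$ or $x^*$. To bound the error, note that $1_{A_n}-\mu_\rho$ is supported in the strip $||y|-\rho|\le\d_y$. For $s\ge\d^4$ this strip has $O(s^{5/4})$ sites in $B(z,s)$. Hence omitting those sites and replacing $2\ell f$ by $g$ costs $O(\log\d)$. Also
\[
(n-\pi\rho^2)f(0)=(r(n)-\rho)\big(1+O((\ell+\d+R^{1/20})/R)\big).
\]
As $\ell\le C\min(\d^4,R)$, we get $\mathrm{Err}=O(\log\d+\ell/\d)$ if $\d\le R^{1/8}$, and $\mathrm{Err}=O(\ell\eta)$ in all cases.

Now let $\d>\d_*$, so that $\d$ is good. We show that $(n,\rho)$ is $\d/2$-flat. Only the sites $x\in B(z,\d^4)$ need to be checked, and by \eqref{apriori} we may assume that $|x|\ge R/2$. By (G1) and \eqref{far} with $\d'=\d$, the identity becomes
\begin{equation}\label{identity2}
u_n(x)-v_\rho(x)=u_n(x^*)-{\sum}'(1_{A_n}-\mu_\rho)g+O(\ell\eta).
\end{equation}

\emph{Lower bound.} Take $\bar\rho=\rho$ and any admissible $x$. Since $g$ is positive inside the circle of radius $\rho$ and negative outside, $(1_{A_n}-\mu_\rho)g\le0$ unless $||y|-\rho|\le1$. On that layer $|g|\le C\ell|y-x|^{-2}$, which sums to $O(1)$. Thus
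\begin{equation}\label{lower}
u_n(x)\ge v_\rho(x)-C\eta(\eta+d_\rho(x)),
\end{equation}
a bound which is trivial when $d_\rho(x)<\eta$. By \eqref{v} and \eqref{apriori}, every $x\in B(z,3\d^4)$ with $d_\rho(x)\ge C\eta$ is occupied.

\emph{Upper bound.} Let $x\in B(z,\d^4)$. If $|x|\ge\rho+\d$, then $x\notin A_n$ and there is nothing to prove. Otherwise take $\bar\rho=\rho+3\d$. Then $\ell\asymp\d+d_\rho(x)$, and $u_n(x^*)=0$ by flatness. On the strip outside $B(z,3\d^4)$ we have $|g|\le C\ell\d_y|y-z|^{-2}$, which sums to $O(\ell\d^{-2})$. On the strip inside $B(z,3\d^4)$ we have
\[
0<g(y)\le\log\big(1+C\ell^2|y-x|^{-2}\big),
\]
so each ring $\{t\le|y|\le t+1\}$ contributes $O(\ell)$. By the lower bound, $1_{A_n}-\mu_\rho$ is negative on only $O(\eta)$ of these rings. Therefore \eqref{identity2} gives
\begin{equation}\label{upper}
u_n(x)+{\sum_y}'g(y)1_{\{y\in A_n\cap B(z,3\d^4),\ |y|\ge\rho+1\}}\le v_\rho(x)+C\eta(\d+d_\rho(x)).
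\end{equation}
If $|x|\ge\rho+\d/2$, then $v_\rho(x)=0$, and $g\ge1$ on $B(x,\d/4)$ by \eqref{green}. So $|A_n\cap B(x,\d/4)|\le C\d^{9/5}$, and (G3) forces $x\notin A_n$. For $\d_0$ large we have $C\eta\le\d/4$, so this together with \eqref{lower} and \eqref{upper} proves $\d/2$-flatness. The result follows by induction.
\end{proof}

Apply the proposition with $\d_*=\d(z)$ and $\rho=R\pm2\d_*$. At the corresponding times, $z$ is respectively occupied and empty. Hence
\begin{equation}\label{eps}
\eps_z:=(L(z)+G_z)1_{\Omega_z}\qquad\text{satisfies}\qquad|\eps_z|\le3\d(z).
\end{equation}
Theorem \ref{T:site} now follows from Lemmas \ref{L:cov}, \ref{L:good} and \ref{L:apriori}. We note for later use that $\Omega_z$, $\d(z)1_{\Omega_z}$ and $\eps_z$ depend only on the data in $B(0,2|z|)$.

\section{Proof of Theorem \ref{T:main}}
\subsection{The correction is local}
For sites $z,z'$, let $\eps_{z,z'}$ be the variable $\eps_{z'}$ computed from the shifted data $(\omega_{y+z-z'})_y$. It depends only on the data in $B(z,3|z'|)$.

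\begin{prop}[Locality]\label{P:local}
Let $|z|\ge|z'|$ and $\big|z/|z|-z'/|z'|\big|\le10/|z'|$. Let $\d$ be the largest power of two with $\d^{200}\le|z'|$. Then the event
\[
\Omega_z\cap\{\d(z)\le\d/2\}\cap\{|\eps_z-\eps_{z,z'}|>\d^{-1/4}\}
\]
is $(3|z'|,O(|z'|^{-\infty}))$-rare at $z$, uniformly in $z$.
\end{prop}
\begin{proof}
Consider a second cluster which uses the same instructions but has its source at $z-z'$. Mark the objects attached to it and to the site $z$ with primes, so that $R'=|z'|$ and $\eps'_z=\eps_{z,z'}$. Let $\Lambda=\Lambda_{\d^{10}}$ and $w=\lfloor v_R\rfloor$. On $\Lambda$ the two geometries almost agree: $v_R$ and its primed version differ by $O(\d^{-80})$. For the same $x\in B(z,\d^4)$ and radii $R+i$, $R'+i$ with $|i|\le2\d$, the two versions of $\ell$ and of $\partial_ef$ differ by $O(\d^{-190})$.

We discard four events, each of which is rare in the required sense.

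(1) The event that $\Omega'_z$ fails or $\d'(z)>\d/2$. It depends only on the data in $B(z,3R')$, and Lemmas \ref{L:good} and \ref{L:apriori} apply.

(2) The event that $|G_z^\Lambda|>\d$ or $|G_z^\Lambda-G_z'^\Lambda|>1/\d$. The variances are $O(\log\d)$ and $O(\d^{-80})$.

(3) The event that, in either cluster, $|\cN^\Lambda(u_n,f)-\cN^\Lambda(w,f)|>\d^{-1/2}$ for some $f\in\cF_\d$ with $\ell\ge\d^3$ and some $n$ with $|u_n-w|\le C\d_y(\d_y+d_R)$ on $\Lambda$. By \eqref{F1}, the sum in Lemma \ref{L:noise} is $O(\d^{-2}\log\d)$.

(4) To describe the last event, condition on the data outside $\Lambda$. This fixes the times
\[
n'_j=\big\lceil\pi\big(R'-G'_z+G_z'^\Lambda+j/\d\big)^2\big\rceil,\qquad j\in\Z,\quad|j|\le\d^3.
\]
For one such $j$, run the second cluster up to time $n'_j$, and call the instructions it has not used \emph{fresh}. Then run the first cluster. Let $Q=B(z,\d^4)$, which contains neither source. At most $u'_{n'_j}(x)+1$ instructions pointing to a site $x\in Q$ are not fresh. When the $k$th fresh step out of $x$ is made, $x$ has had $u'_{n'_j}(x)+k+1$ arrivals. So the $k$th fresh step into $x$ has already occurred, and we link these two steps. The fresh steps made from $Q$ are thereby arranged in chains, each beginning with an entrance into $Q$. The chain to which a step belongs is known before its instruction is read. Hence each chain, after its entrance, is an initial segment of a simple random walk.

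Let $S=Q\cap\cC_{3\d^3}(R)$, which has $O(\d^7)$ sites. We discard the event that, for some $j$, one of the first $\d^{20}$ chains travels a distance $\d^4/2$ within $S$. By Lemma \ref{L:cross} its conditional probability is at most $C\d^{23}e^{-c\sqrt\d}$. We also discard the same event with the two clusters exchanged.

Assume that $\Omega_z$ holds, that $\d(z)\le\d/2$, and that none of (1)--(4) occurs. Let $n=\tau_z$ and $t=r(n)+G_z-R=\eps_z$. Choose $n'$ among the $n'_j$ so that $t'=r(n')+G'_z-R'$ satisfies $\frac12\d^{-1/4}\le t'-t\le\d^{-1/4}$. Choose an integer $i$ within distance $1$ of both $t$ and $t'$. By \eqref{eps}, $|i|\le2\d$. By Proposition \ref{P:flat}, the pairs $(n,R+i)$ and $(n',R'+i)$ are $\d$-flat for their respective clusters.

Let $x\in Q$ with $|x|<R-3\d^3$, and use \eqref{identity} with $\bar\rho=\rho=R+i$. Here $\ell\ge\d^3$ and $u_n(x^*)=0$. On the strip $|g|\le C\ell\d_y|y-x|^{-2}$, so the sum in \eqref{identity} is $O(\d^2)$. By (3), and \eqref{far} with $\d'=\d^{10}$,
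\[
u_n(x)=v_{R+i}(x)+2\ell\big(t-i+\cN^\Lambda(w,f)-G_z^\Lambda+O(\d^{-1/2})\big).
\]
The same holds for the second cluster, with the same $w$. Since $\sum_\Lambda w=O(\d^{160})$, subtraction gives
\[
u'_{n'}(x)-u_n(x)=2\ell\big(t'-t+O(\d^{-1/2})\big)>0.
\]
If instead $x\in Q$ and $|x|>R+3\d^3$, then $u_n(x)=0$. So up to time $n$, all fresh steps from $Q$ are made from $S$.

If $z\notin A'_{n'}$, the step which brought the first cluster to $z$ was fresh. Its chain crossed $Q$ within $S$, and it is among the first $\d^{20}$ because $n$ is $\d$-regular. This is excluded by (4). Hence $z\in A'_{n'}$, so $\eps'_z\le t'\le\eps_z+\d^{-1/4}$. Exchanging the clusters gives the opposite inequality.
\end{proof}

\subsection{Gaussian estimates}
Write $m(R)=\sqrt2\log R-\frac3{2\sqrt2}\log\log R$ and $m=m(R)$. Let $q\in\{2,3\}$. Let $(T_b)$ be generation $N$ of the $q$-ary branching random walk with independent centred Gaussian steps of variance $\log q$, and put $m_N=m(q^N)$. We use three known results.
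\begin{itemize}
\item[(B1)] We have $\P(\max T_b\ge m_N+y)\le C(1+y)e^{-\sqrt2y}$ for $y\ge0$, and this probability is at least $ce^{-\sqrt2y}$ for $0\le y\le\sqrt N$ \cite{Aid,Mal}.
\item[(B2)] The point process $\{T_b-m_N\}$ converges vaguely in law to $\{p_i+\Delta_{ij}\}$. Here, given a positive random variable $Z$, the $p_i$ are Poisson with intensity $Ze^{-\sqrt2x}dx$, and the point processes $\{\Delta_{ij}\}_j$ are i.i.d.\ and independent of $Z$ and $(p_i)$ \cite{Mad}.
\item[(B3)] If $(X_i)_{1\le i\le R}$ is centred Gaussian with covariance $\log\frac R{1+|i-j|}+O(1)$, then $\max X_i-m(R)$ is tight \cite[Theorem 1.2]{DRZ}.
\end{itemize}
The next lemma is a variant of the inequalities of Kahane \cite{Kah} and Sudakov--Fernique.

\begin{lemma}\label{L:compare}
Let $Y,Y'$ be centred Gaussian vectors with $\var Y_i\le\var Y'_i+\nu$ and $\E(Y_i-Y_j)^2\le\E(Y'_i-Y'_j)^2+2\nu$ for all $i,j$. For $0<p<1$,
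\[
\E\Big(\sum e^{2Y_i}\Big)^p\le e^{2p\nu}\,\E\Big(\sum e^{2Y'_i}\Big)^p.
\]
\end{lemma}
\begin{proof}
Take $Y,Y'$ independent and $Y^t=\sqrt{1-t}\,Y+\sqrt t\,Y'$. Let $Z=\sum e^{2Y^t_i}$, $\pi_i=e^{2Y_i^t}/Z$ and $\Gamma=\cov Y'-\cov Y$. Gaussian integration by parts gives
\[
\frac d{dt}\E Z^p=2p\,\E\Big[Z^p\Big(p\sum_i\pi_i\Gamma_{ii}+\frac{1-p}2\sum_{i,j}\pi_i\pi_j(\Gamma_{ii}+\Gamma_{jj}-2\Gamma_{ij})\Big)\Big]\ge-2p\nu\,\E Z^p.\qedhere
\]
\end{proof}

Choose $N$ with $\frac12\le2\pi R/q^N\le2q$. For $0\le h\le N$, divide the circle of radius $R$, starting at angle $0$, into $q^{N-h}$ equal \emph{arcs of height $h$}. Sites are assigned to arcs by their argument. Let $\varrho(z,z')=q^h$, where $h$ is the least height of an arc containing both sites. On $\cC_K(R)$ we have $1+|z-z'|\le C_K\varrho(z,z')$. Below, $\|\cdot\|_\gamma$ is the $\ell^\gamma$ norm of a vector.

\begin{lemma}\label{L:norm}
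Let $X$ be a centred Gaussian field on $\cA\subset\cC_K(R)$, with $\var X_z\le\log R+\nu$ and $\E(X_z-X_{z'})^2\le2\log\varrho(z,z')+2\nu$. Then
\[
\E\|e^{X-m}\|_2\le Ce^\nu(|\cA|/R)^{1/2}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{L:compare} it suffices to show that, for weights $k_b\ge0$,
\begin{equation}\label{BRW}
\E\Big(\sum_bk_be^{2(T_b-m_N)}\Big)^{1/2}\le C\Big(q^{-N}\sum_bk_b\Big)^{1/2}.
\end{equation}
Averaging over the automorphisms of the tree and using Jensen's inequality reduces this to $k_b=1$.

Let $y\ge0$ and let $t\ge1$ be an integer. Suppose that at least $e^{\sqrt2t}$ particles lie above $m_N+y-3t/4$, and run $t^2$ more generations. By the lower bound in (B1), with conditional probability at least $c$ some descendant exceeds
\[
m_N+m_{t^2}+y+t/4\ge m_{N+t^2}+y+t/8-C.
\]
By the upper bound in (B1), our supposition has probability at most $Ce^{-\frac43(y+t/8)}$. So with probability at least $1-Ce^{-4y/3}$ it fails for every $t$, and no particle exceeds $m_N+y$. Since $3/2>\sqrt2$, we then have $\|e^{T-m_N}\|_2\le Ce^y$. Integrating in $y$ proves \eqref{BRW}.
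\end{proof}

We can now show that rare events are also rare at extreme sites.

\begin{lemma}\label{L:transfer}
Let $X=\pm\sqrt{2\pi}\,G$ and $s\ge2$. Suppose that $E_z$ is $(s,p)$-rare at $z$ for each $z\in\cC_K(R)$. Then
\[
\E\big\|(e^{X_z-m}1_{E_z})_{z\in\cC_K(R)}\big\|_2\le C_Ks^Cp^{1/4}.
\]
\end{lemma}
\begin{proof}
Condition on the data in $B(0,R-s-2K)$, and let $\Phi$ be the part of $X$ coming from those sites. By Lemma \ref{L:cov}(a), $\var(X_z-\Phi_z)\le\log s+C_K$. By Cauchy--Schwarz, the conditional mean of $e^{2X_z}1_{E_z}$ is at most $C_Ks^Cp^{1/2}e^{2\Phi_z}$. Apply Jensen's inequality conditionally, and then Lemma \ref{L:norm} to $\Phi$, whose variances and increments are smaller than those of $X$.
\end{proof}

The last estimate rules out two extreme sites at an intermediate distance. Take distinct non-adjacent arcs $I,I'$ of height $h\ge1$, whose smallest common arc has height $h+i$. Rotate the pair $(I,I')$ into each of the arcs of height $h+i$. We call the set of pairs of sites lying in one of the resulting products $I\times I'$ an \emph{$(h,i)$-class}.

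\begin{lemma}\label{L:pairs}
Let $X$ be a centred Gaussian field on a subset of $\cC_K(R)$, with
\[
\log\frac R{\varrho(z,z')}-\nu\le\cov(X_z,X_{z'})\le\log\frac R{1+|z-z'|}+\nu.
\]
Assume that the covariance varies by at most $\nu$ on $I\times I'$ whenever $I,I'$ are distinct non-adjacent arcs of equal height. Then, summing over any $(h,i)$-class,
\[
\E\Big(\sum e^{2(X_z+X_{z'}-2m)}\Big)^{1/4}\le C_{K,\nu}\,q^{-i/2}\min(h,N-h)^{-3/(2\sqrt2)}.
\]
\end{lemma}
\begin{proof}
We compare $Y_{zz'}=X_z+X_{z'}$ with $Y'_{zz'}=2T_I+T^I_z+T^{I'}_{z'}$. Here $T$ is a branching random walk with $N-h$ generations, indexed by the arcs of height $h$. The $T^I$ are further independent ones with $h$ generations, indexed by the arcs of height $0$ in $I$.

We have $\var Y\le4\log R-2\log q^h+C=\var Y'+O(1)$. Consider two pairs $(z,z')$ and $(y,y')$. If they lie in the same $I\times I'$, then $|\cov(X_z-X_y,X_{z'}-X_{y'})|\le2\nu$. The mean square increment of $Y$ is then at most $2\log\varrho(z,y)+2\log\varrho(z',y')+C$. Otherwise, all four values of $\varrho$ between the two pairs equal $\varrho(z,y)$. Since $\E(X_z-X_{z'})^2$ and $\E(X_y-X_{y'})^2$ are at least $2\log q^h-C$, the increment is at most $8\log\varrho(z,y)-4\log q^h+C$. In both cases this is the increment of $Y'$ up to a constant, so Lemma \ref{L:compare} applies.

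Put $U_I=\|(e^{T^I_z-m_h})_{z\in I}\|_2$, so that $\E U_I\le C_K$ by \eqref{BRW}. Then
\[
\Big(\sum e^{2(Y'-2m)}\Big)^{1/4}\le e^{m_h+m_{N-h}-m}\Big(\sum_Ie^{2(T_I-m_{N-h})}U_IU_{I'}\Big)^{1/2}.
\]
The prefactor is $O(\min(h,N-h)^{-3/(2\sqrt2)})$, and $I$ runs over a fraction $q^{-i}$ of the arcs of height $h$. Conclude by Jensen's inequality given $T$, and \eqref{BRW}.
\end{proof}

\subsection{Convergence in law}
Let $\sigma=1$ and $\cA=\{z:R<|z|\le3R/2\}$ for the outer error. Let $\sigma=-1$ and $\cA=\{z:R/2\le|z|\le R\}$ for the inner error. Set
\[
X_z=\sigma\sqrt{2\pi}\,G_z,\qquad H_z=X_z-\sqrt{2\pi}\big(\big||z|-R\big|+\sigma\eps_z\big),\qquad M_R=\max_{z\in\cA}H_z.
\]
We will show that, for some random $\cZ\in(0,\infty)$ and all $x$,
\begin{equation}\label{goal}
\lim_{R\to\infty}\P(M_R\le m+x)=\E\exp\big(-\cZ e^{-\sqrt2x}\big).
\end{equation}
This implies Theorem \ref{T:main}. Indeed, with probability tending to one all the events $\Omega_z$, $z\in\cA$, hold, and then $H_z=\sigma\sqrt{2\pi}(R-r(\tau_z))$. Take $R=r(n)+\sigma(m(r(n))/\sqrt{2\pi}+x)$. Apart from ties, and an event of vanishing probability given by \eqref{JLS}, the event in the theorem is $\{M_R\le m(r(n))+\sqrt{2\pi}\,x\}$. Moreover $m(R)-m(r(n))\to0$, and the limit in \eqref{goal} is continuous.

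\medskip\noindent\emph{Step 1: tightness.}
If $\d(z)=\d>\d_0$, then $\d$ is not good. By Lemmas \ref{L:good} and \ref{L:transfer}, on each annulus of unit width in $\cA$ and for $K\ge\d_0$,
\begin{equation}\label{tail}
\E\big\|(e^{X_z-m+8\d(z)}1_{\{\d(z)>K\}})_z\big\|_2\le C\sum_{\d>K}e^{8\d}\d^C\exp(-c\d^{13/12}),
\end{equation}
which tends to $0$ as $K\to\infty$. By \eqref{eps}, $\sqrt{2\pi}|\eps_z|\le8\d(z)$. Using Lemma \ref{L:norm} and summing over the annuli, we get
\begin{equation}\label{tight}
\E\|e^{H-m}\|_2\le C,
\end{equation}
and the sites outside $\cC_K(R)$ contribute at most $Ce^{-K}$. In particular $M_R-m$ is tight from above. By (B3), applied along an arc, with probability close to one some $z\in\cA\cap\cC_2(R)$ has $X_z\ge m-t$, if $t$ is large. By \eqref{tail}, with probability close to one all such sites have $\d(z)\le K$, if $K$ is large. Hence $M_R-m$ is tight.

\medskip
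Until Step 6 we let $R\to\infty$ along a sequence with $2\pi R/q^N\to\lambda\in[1,q]$. We fix $\gamma\ge3$ and study
\[
F_R(x)=\E\exp\big(-\|e^{H-m-x}\|_\gamma^\gamma\big).
\]
We use parameters $K,R_1,\zeta,j,k$. A quantity is \emph{negligible} if it tends to zero when $R,k,j,1/\zeta,R_1,K$ tend to infinity in this order. As $\|\cdot\|_\gamma\le\|\cdot\|_2$, changing the vector $e^{H-m}$ by a vector whose $\ell^2$ norm is negligible in probability changes $F_R$ negligibly, locally uniformly in $x$.

\medskip\noindent\emph{Step 2: local marks.}
Call the $q^k$ arcs of height $N-k$ \emph{sectors}. Let $\theta_\alpha$ be the unit vector through the middle of sector $\alpha$, and let $z'_\alpha$ be a site nearest to $R_1\theta_\alpha$. For $z$ in sector $\alpha$, let $\hat\eps_z$ be $\eps_{z,z'_\alpha}$ truncated to $[-3K,3K]$. We restrict $\cA$ to $\cC_K(R)$, and replace $\eps_z$ by $\hat\eps_z$. The error is negligible: use \eqref{tail} for the sites with $\d(z)>K$, and Proposition \ref{P:local} with Lemmas \ref{L:norm} and \ref{L:transfer} for the others.

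\medskip\noindent\emph{Step 3: identical blocks.}
Call the arcs of height $j$ \emph{blocks}. Their length tends to $l=\lambda q^j$. Put $D=\zeta^2l$.

Consider the open set of unit vectors $\theta$ such that every point of $[-1,1]$ is at distance less than $\zeta/2$ from $\{p\cdot\theta:p\in B(0,t_0)\}$. As $t_0$ grows, these sets exhaust the directions of irrational slope. So for some $t_0=t_0(\zeta)$ and all large $k$, the set contains all but a fraction $\zeta$ of the $\theta_\alpha$. We retain only these sectors. For each of their blocks $b$ we can choose a site $z_b$, within distance $t_0+1$ of the midpoint of $b$, with $||z_b|-R|\le\zeta$. Define
\begin{align*}
\cP_\alpha&=\{p\in\Z^2:0<\sigma p\cdot\theta_\alpha\le K,\ |p\cdot\theta_\alpha^\perp|\le(\tfrac12-2\zeta)l\},\\
\cQ_\alpha&=\{p\in\Z^2:|p\cdot\theta_\alpha|\le D-1,\ |p\cdot\theta_\alpha^\perp|\le(\tfrac12-\zeta)l\}.
\end{align*}
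For $j,k,R$ large, the rectangles $z_b+\cQ_\alpha$ are disjoint from each other and from $B(0,R-D)$. For $z=z_b+p$ with $p\in\cP_\alpha$, the mark $\hat\eps_z$ depends only on the data in $z_b+\cQ_\alpha$, and $||z|-R-p\cdot\theta_\alpha|\le2\zeta$.

The union $\cA'$ of the sets $z_b+\cP_\alpha$ differs from $\cA\cap\cC_K(R)$ in $O_K(\zeta R)$ sites. To count the sites within $2\zeta$ of a circle, we have used the classical estimate $|B(0,R)|=\pi R^2+o(R)$. By Lemma \ref{L:norm}, we may thus take $\cA'$ as the index set, and replace $||z|-R|$ by $|p\cdot\theta_\alpha|$.

Next write $X=\Phi+\tilde X+J$, where $\Phi=\sigma\sqrt{2\pi}\,G^D$ and, for $z\in z_b+\cP_\alpha$,
\[
\tilde X_z=\sigma\sqrt{2\pi}\sum_{y\in(z_b+\cQ_\alpha)\setminus\{z\}}\beta_y\big(2((z-y)\cdot\theta_\alpha)_+^2\big)\cdot\overline{\Big(\frac{\theta_\alpha}{\pi(z-y)^2}\Big)}.
\]
We claim that $\var J_z$ and $|\cov(J_z,X_{z'})|$ are $O_K(\zeta^2)$ for $j,k,R$ large. The contribution of the rectangle $z_b+\cQ_\alpha$ to both tends to $0$ as $R,k\to\infty$. Any other site $y$ occurring in $J_z$ has $|y|>R-D$, and satisfies $|y-z|\ge\zeta l/2$ or $|y|\le R-D+2$. On each unit ring in this range, $v_{|z'|}(y)|y-z'|^{-2}$ sums to $O(D)$. So these sites contribute $O(D^2/(\zeta l)^2+1/D)$, which proves the claim.

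Consequently Lemma \ref{L:norm} applies to $X\pm2J/\zeta$ with $\nu=O_K(1)$. Since $|e^{-J}-1|\le\zeta e^{2|J|/\zeta}$, dropping $J$ is negligible. We have now replaced $H_z$, for $z=z_b+p\in\cA'$, by
\[
\Phi_z+Y_z,\qquad\text{where}\qquad Y_z=\tilde X_z-\sqrt{2\pi}\big(|p\cdot\theta_\alpha|+\sigma\hat\eps_z\big).
\]
The vectors $(Y_{z_b+p})_{p\in\cP_\alpha}$ are independent of each other and of $\Phi$. Their law depends on the sector, but not on $b$ or $R$.

\medskip\noindent\emph{Step 4: replacing $\Phi$ by a tree.}
For $z$ in block $b$ of sector $\alpha$, put $\Phi'_z=\Xi_\alpha+T_b^\alpha+\chi_b$. The following ingredients are independent of each other and of the data. The vector $(\Xi_\alpha)$ is a copy of $\sqrt{2\pi}\,G$ at sites nearest to the points $q^k\theta_\alpha$. Each $T^\alpha$ is a branching random walk with $N-k-j$ generations, indexed by the blocks of $\alpha$. Each $\chi_b$ is centred Gaussian with variance
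\[
c_0-\log(2\pi\zeta^2)+k\log q-\var\Xi_\alpha,
\]
which is positive for small $\zeta$. Thus $\var\Phi'_z=\log(R/D)+c_0+o(1)$.

Let $\Gamma=\cov\Phi'-\cov\Phi$. Sites of $\cA'$ with $|z-z'|\le\sqrt l$ lie in the same block. By Lemma \ref{L:cov}(b) and (c), $\Gamma(z,z')$ is therefore uniformly negligible when $|z-z'|\le\sqrt l$ or $|z-z'|\ge R/l$. In general, up to $O(1)$, the covariance of $\Phi'$ equals
\[
\log\frac RD,\qquad\log\frac R{\varrho(z,z')},\qquad\log\frac R{Rq^{-k}+|z-z'|}
\]
for sites in the same block, in different blocks of one sector, and in different sectors respectively. With Lemma \ref{L:cov}(a), this gives
\begin{equation}\label{Gamma}
-C_{K,\zeta}-\log\frac{\varrho(z,z')}{1+|z-z'|}\le\Gamma(z,z')\le C_{K,\zeta}.
\end{equation}
It also shows that $\Gamma$ varies by at most $C_{K,\zeta}$ on the product of two distinct non-adjacent arcs of equal height. Let $\Phi^t=\sqrt{1-t}\,\Phi+\sqrt t\,\Phi'$. The field $\Phi^t+\tilde X$ has covariance $\cov X+t\Gamma+O_K(1)$. It thus satisfies the hypotheses of Lemma \ref{L:pairs}, with $\nu$ depending only on $K$ and $\zeta$.

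Set $Z_z=e^{\gamma(\Phi^t_z+Y_z-m-x)}$ and $Z=\sum Z_z$. Gaussian integration by parts gives
\[
\frac d{dt}\E e^{-Z}=\frac{\gamma^2}2\,\E\Big[e^{-Z}\Big(\sum_{z,z'}\Gamma(z,z')Z_zZ_{z'}-\sum_z\Gamma(z,z)Z_z\Big)\Big].
\]
As $(Z+Z^2)e^{-Z}$ is bounded, only the pairs with $\sqrt l<|z-z'|<R/l$ remain to be considered. For such a pair, let $h$ be the largest height at which its two arcs are distinct and non-adjacent. These arcs are at most $2q$ arcs apart, so $q^h\asymp|z-z'|$ and $\min(h,N-h)\ge j/3$. For each $(h,i)$ the pairs fill a bounded number of $(h,i)$-classes, on which $|\Gamma|\le C_{K,\zeta}(1+i)$ by \eqref{Gamma}. On one class,
\[
e^{-Z}\sum Z_zZ_{z'}\le\min\Big(1,\sum Z_zZ_{z'}\Big)\le\Big(\sum(Z_zZ_{z'})^{2/\gamma}\Big)^{1/4}.
\]
Since $|Y-\tilde X|\le CK$, Lemma \ref{L:pairs} bounds the total contribution of these pairs by
\[
C_{K,\zeta,\gamma,x}\sum_{i\ge1}(1+i)q^{-i/2}\sum_{h\ge j/3}h^{-3/(2\sqrt2)}.
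\]
This is negligible because $3>2\sqrt2$. We may therefore replace $\Phi$ by $\Phi'$.

\medskip\noindent\emph{Step 5: the limit for the tree.}
We have shown that $F_R(x)$ differs negligibly from $\E\exp(-e^{-\gamma x}Z')$, where
\[
Z'=\sum_\alpha e^{\gamma\Xi_\alpha}\sum_{b\in\alpha}e^{\gamma(T^\alpha_b-m)}U_b,\qquad U_b=e^{\gamma\chi_b}\sum_{p\in\cP_\alpha}e^{\gamma Y_{z_b+p}}.
\]
Fix all parameters except $R$. In each sector the $U_b$ are i.i.d.\ and integrable, with a law not depending on $R$. Also $m-m_{N-k-j}$ converges. The blocks with $T_b^\alpha\le m-t$ contribute to the inner sum a conditional mean of at most $Ce^{-(\gamma-2)t}\|e^{T^\alpha-m}\|_2^2$. By \eqref{BRW}, this is small in probability for large $t$, uniformly in $R$.

By (B1) and (B2), each inner sum therefore converges in law to $\sum_ie^{\gamma p_i}U'_i$, with $U'_i$ i.i.d.\ and independent of $(p_i)$. By the exponential formula for Poisson processes and a change of variable, the Laplace transform of this limit at $s$ is $\E\exp(-c_\alpha Zs^{\sqrt2/\gamma})$ for a constant $c_\alpha$, with $Z$ as in (B2). The sectors are independent given $\Xi$. Hence $\E\exp(-e^{-\gamma x}Z')$ converges to a function in the family
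\[
\mathfrak G=\big\{x\mapsto\E\exp(-\cZ e^{-\sqrt2x}):\ \cZ\text{ a random variable in }[0,\infty]\big\}.
\]
The functions in $\mathfrak G$ are $1$-Lipschitz, and $\mathfrak G$ is closed under pointwise limits because $[0,\infty]$ is compact. As all our errors were negligible, $F_R$ converges to some $F^\gamma\in\mathfrak G$.

\medskip\noindent\emph{Step 6: conclusion.}
Let $\eps>0$. If $M_R>m+x+\eps$, then $\|e^{H-m-x}\|^\gamma_\gamma\ge e^{\gamma\eps}$. If $M_R\le m+x-\eps$, then $\|e^{H-m-x}\|_\gamma^\gamma\le e^{-(\gamma-2)\eps}\|e^{H-m-x}\|_2^2$. By \eqref{tight},
\[
F_R(x-\eps)-o(1)\le\P(M_R\le m+x)\le F_R(x+\eps)+o(1)
\]
as $\gamma\to\infty$, uniformly in $R$. Since the $F^\gamma$ are $1$-Lipschitz, $\P(M_R\le m+x)$ converges along our sequence to a function in $\mathfrak G$. By Step 1, the corresponding $\cZ$ lies in $(0,\infty)$ almost surely.

Interlacing two sequences shows that this limit depends only on $(q,\lambda)$. Call it $F_{q,\lambda}$. Since $\log2/\log3$ is irrational, for any $\lambda\in[1,2]$ and $\lambda'\in[1,3]$ there is a sequence along which both $2\pi R/2^N\to\lambda$ and $2\pi R/3^{N'}\to\lambda'$. Hence $F_{2,\lambda}=F_{3,\lambda'}$, and $F_{2,\lambda}$ does not depend on $\lambda$. Every sequence $R\to\infty$ has a subsequence of the type considered. This proves \eqref{goal}, and with it Theorem \ref{T:main}.\qed

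\end{document}
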